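\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{condition}{Condition}
\renewcommand{\thecondition}{E\arabic{condition}}
\newtheorem*{conditionL}{Condition CLWE}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\ind}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\hQ}{\widehat Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\pto}{\overset{p}{\to}}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\med}{med}
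\newcommand{\step}[1]{\medskip\noindent\textsc{#1}}

\begin{document}
\title{EXACT INFERENCE FOR EXTREMAL QUANTILE REGRESSION}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Inference on regression quantiles in the tails rests on extreme value assumptions that are hard to check. This paper determines the cost of doing without them. Call a confidence interval for a coefficient exact if it has at least nominal coverage at every sample size and under every law satisfying the linear conditional quantile restriction. Let $k$ be the quantile index times the sample size, and $d$ the number of regressors. We construct an exact interval whose length at regular laws is arbitrarily close to that of the Wald interval when $d^3=o(k)$. For fixed $d$, it has the extreme value rate at large finite $k$, and a weighted version comes arbitrarily close to the efficiency bound at intermediate orders. For growing $d$, the optimal length of an exact interval is of order $1+(d^3/k)^{1/4}$ standard errors, up to a factor $(\log d)^{1/4}$. For exact intervals computable in polynomial time, it is $d^{1/2-o(1)}$ standard errors, under a standard hardness assumption from lattice cryptography. The results in growing dimension also cover central quantiles, including the median.
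\end{abstract}

\section{Introduction}

The regression quantiles of Koenker and Bassett (1978) play the role of order statistics in a linear model. In studies of value-at-risk, low birthweights and production frontiers, the quantile index $\tau$ is small, and precision is governed by the order $k=\tau T$ rather than by the sample size $T$. Chernozhukov (2005) found the limit laws of regression quantiles when $k$ stays bounded and when $k\to\infty$ with $\tau\to0$, and named reliable inference as the first problem for further work. Chernozhukov and Fern\'andez-Val (2011) made these laws usable through self-normalization and subsampling. Their methods, like later nonparametric ones [e.g., Daouia, Stupfler and Usseglio-Carleve (2023)], are asymptotic and need regularly behaved tails.

Without regressors no such assumption is necessary. Two order statistics bracket a quantile with a known probability, and the resulting interval is asymptotically efficient as $k\to\infty$. The first of these properties has a regression counterpart. The signs of the true errors have a known law, which gives exact regions for the whole coefficient vector [Chernozhukov, Hansen and Jansson (2009) and Coudin and Dufour (2009); see also Cella (2023)]. An interval for one coefficient is then obtained by projection. With $d$ regressors this lengthens the interval by the Scheff\'e factor, which is of order $\sqrt d$ and persists as $T\to\infty$.

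The purpose of this paper is to find how much of that loss is necessary. Measured in standard errors at regular laws, the shortest exact interval has length of order
\[
1+(d^3/k)^{1/4},
\]
up to a factor $(\log d)^{1/4}$. When $d^3=o(k)$ the loss can be made arbitrarily small, even in the constant. If the interval must be computed in time polynomial in $T$ and $d$, however, nearly the whole factor $\sqrt d$ returns, provided that the continuous learning with errors problem is hard. Romano and Wolf (2000) reconciled exactness and efficiency for the mean of a bounded variable, and Jang and Cand\`es (2023) ask whether this can be done for a localized quantile. For quantile regression coefficients, we know of no earlier exact interval that is efficient, and of no lower bound of either kind.

The paper proceeds as follows. Section~2 gives the model. Section~3 constructs the interval. It confines the nuisance coefficients to a preliminary region, as in Berger and Boos (1994), and then tests one linear combination of the score, as Chaudhuri and Zivot (2011) and Andrews (2018) do asymptotically under weak identification. The combination is found by perturbing the linear program, a device of Parzen, Wei and Ying (1994). Section~4 bounds the length. It uses a tail version, free of logarithms, of the score linearization developed for central quantiles by Welsh (1989), He and Shao (2000), Belloni et al.\ (2019) and Pan and Zhou (2021). Section~5 shows that the remainder in this linearization is a real obstacle to exact inference. Section~6 treats computation. The closest results known to us there are the hardness of agnostic learning of halfspaces [Diakonikolas, Kane and Ren (2023)] and the statistical query bounds for adaptive robust confidence sets of Diakonikolas et al.\ (2026). Section~7 compares the rates, Section~8 concludes, and the proofs are in Section~9.

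\section{The setting}

We observe $(Y_t,X_t)\in\R\times\R^d$ for $t=1,\dots,T$, with $T\ge2$. Let $\cF_t$ be generated by $X_t$ and all earlier observations. For a given $\tau\in(0,1/2]$, the model states that, for some $\beta\in\R^d$,
\begin{equation}\label{model}
P(Y_t\le X_t'\beta\mid\cF_t)=\tau\quad\text{a.s.},\qquad t=1,\dots,T.
\end{equation}
For independent data this is the usual linear quantile restriction at the single index $\tau$. For time series it says that the quantile given the past is correctly specified. The regressors may contain lagged responses, and may be unbounded or nonstationary.

Fix $\alpha\in(0,1/2)$ and $\psi\in\R^d\setminus\{0\}$, and put $k=\tau T$. A random interval $\cC$ is \textit{exact} if
\[
P(\psi'\beta\in\cC)\ge1-\alpha\qquad\text{for every pair $(P,\beta)$ satisfying \eqref{model}}.
\]
Its length is $\len\cC$, with $\len\emptyset=0$. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, $N$ for a standard normal variable and $\phi$ for its density.

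The next conditions describe the regular laws at which length is evaluated. \textit{They play no part in coverage.} The law, $\tau$, $d$ and $\psi$ may change with $T$, while the constant $K$ may not.

\begin{condition}
The data are i.i.d.\ and satisfy \eqref{model}. The matrix $Q=EXX'$ is positive definite, and $E\exp\{(u'X)^2/K^2\}\le2$ whenever $u'Qu=1$.
\end{condition}

\begin{condition}
For some $\sigma=\sigma_T>0$, the law of $U=(Y-X'\beta)/\sigma$ given $X=x$ has a density $\tau g(u|x)$ on $[-1,1]$. For some $\eta_T\to0$, all $x$ and all $|u|\le1$,
\[
K^{-1}\le g(0|x)\le K,\qquad |g(u|x)-g(0|x)|\le K|u|^{1/2}+\eta_T/\sqrt d .
\]
\end{condition}

\begin{condition}
Either (a) $d\log T=o(k)$, or (b) $d$ is fixed, $k\to\infty$ and $X'Q^{-1}X\le K$.
\end{condition}

Our unit of length is the usual sandwich standard error $s_T$ of the regression quantile:
\begin{equation}\label{se}
s_T^2=\frac{\sigma^2(1-\tau)}k\,\psi'J^{-1}QJ^{-1}\psi,\qquad J=E[g(0|X)XX'].
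\end{equation}
The Wald interval has length $2z_0s_T$, where $P(|N|>z_0)=\alpha$.

\begin{example}[\textit{The extremal model}]\label{ex}
In Conditions R1 and R2 of Chernozhukov (2005), the law of $(Y,X)$ is fixed, $X$ contains an intercept and has compact support, $Q$ is positive definite, and the conditional $u$-quantile is $x'\beta(u)$ for small $u$. After subtraction of a line, the conditional lower tails are uniformly equivalent, up to positive continuous factors, to one tail in a domain of minimum attraction with index $\xi$. His Condition R3 adds tail equivalence and regular variation of the quantile densities. We use only three consequences.

First, under R1 and R2, his Lemma 9.1(ii) gives
\begin{equation}\label{F1}
a_T\{\beta(\tau_1)-\beta(\tau_2)\}=O(1)\quad\text{if $T\tau_1$ and $T\tau_2$ have limits in $(0,\infty)$},
\end{equation}
where $1/a_T$ is the convergence rate of extreme order regression quantiles. Second, R3 and his Theorem 3.1 give a function $q>0$ and a linear function $H$, positive on the support and with $H(EX)=1$, such that
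\begin{equation}\label{F2}
x'\dot\beta(l\tau)/q(\tau)\to H(x)l^{-\xi-1}\quad\text{as $\tau\to0$, uniformly in $x$ and $l\in[1/2,2]$}.
\end{equation}
Here $\dot\beta$ is the derivative of $\beta(\cdot)$. Third, let $\hat\beta(\cdot)$ be the sample regression quantile. If $\tau\to0$ and $k\to\infty$, his Theorem 6.1(ii) and linearity in $x$ give
\begin{equation}\label{F3}
\widehat H(x)\equiv\frac{x'\{\hat\beta(2\tau)-\hat\beta(\tau)\}}{\bar X'\{\hat\beta(2\tau)-\hat\beta(\tau)\}}\pto H(x)\quad\text{uniformly in }x .
\end{equation}
Section~\ref{p42} checks that E1--E3 hold for i.i.d.\ data along such sequences.
\end{example}

\section{An exact confidence interval}

Fix $\eps\in(0,1/2)$. Let $I_0$ index the first $n_0=\lceil\eps T\rceil$ observations, called the pilot sample, and $I_1$ the remaining $n_1$. With $\rho_\tau(u)=(\tau-\ind(u\le0))u$, put, for $i=0,1$,
\begin{gather*}
L_i(b)=\sum_{t\in I_i}\rho_\tau(Y_t-X_t'b),\qquad
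S_i(b)=\sum_{t\in I_i}X_t\{\ind(Y_t\le X_t'b)-\tau\},\\
\hQ_i=n_i^{-1}\sum_{t\in I_i}X_tX_t' .
\end{gather*}
Thus $S_i(b)$ is a subgradient of the convex function $L_i$. Define $z_\eps$, $c_\eps$ and $\varrho$ by
\[
P(|N|>z_\eps)=(1-2\eps)\alpha,\qquad c_\eps=z_\eps+\eps,\qquad \varrho=\alpha\eps^4/25 .
\]
Note that $c_\eps\to z_0$ as $\eps\to0$. Minimizers below are arbitrary measurable selections based on the pilot sample.

\step{Step 1.} Report the whole line unless
\begin{equation}\label{check}
\hQ_0\text{ is nonsingular and }\hQ_1\preceq2\hQ_0 .
\end{equation}
If \eqref{check} holds, form the preliminary region
\[
\cA=\{b\colon S_1(b)'\hQ_0^{-1}S_1(b)\le2kd/(\eps\alpha)\}.
\]

\step{Step 2.} Let $\tilde\beta$ minimize $L_0(b)$, and let $\check\beta$ minimize $L_0(b)-\ell\psi'b$, where $\ell=(kd/\psi'\hQ_0^{-1}\psi)^{1/2}$. Put
\[
\hat v=\check\beta-\tilde\beta,\qquad
w_t=\frac{X_t'\hat v}{\{\tau(1-\tau)n_1\hat v'\hQ_0\hat v\}^{1/2}},\qquad
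V=\tau(1-\tau)\sum_{t\in I_1}w_t^2 .
\]

\step{Step 3.} If $\check\beta$ exists, $\hat v\ne0$, $|V-1|\le\varrho$ and $\max_{t\in I_1}|w_t|\le\varrho$, put
\begin{equation}\label{trim}
\cA^*=\Bigl\{b\in\cA\colon\Bigl|\sum_{t\in I_1}w_t\{\ind(Y_t\le X_t'b)-\tau\}\Bigr|\le c_\eps\Bigr\}.
\end{equation}
Otherwise put $\cA^*=\cA$. Report the smallest closed interval $\cC_\eps$ containing $\{\psi'b\colon b\in\cA^*\}$.

\begin{theorem}[Exact coverage]\label{t31}
The interval $\cC_\eps$ is exact for all $T$, $d$, $\tau$ and $\eps$.
\end{theorem}

\begin{remark}[\textit{The direction}]
At regular laws $\hat v$ is nearly proportional to $J^{-1}\psi$. The statistic in \eqref{trim} then depends on $b$ almost only through $\psi'b$, so projection loses little. At other laws $\hat v$ may be a poor choice, which affects length but not coverage. No density, tail index or normalizing constant is estimated.
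\end{remark}

\begin{remark}[\textit{Critical values}]
The constants are chosen for a short proof that allows lagged responses, and the checks in Step 3 are severe. For independent data, the indicators $\ind(Y_t\le X_t'\beta)$, $t\in I_1$, are independent Bernoulli variables given the pilot sample and all regressors. One can then drop the checks involving $\varrho$ and use conditional quantiles of the two statistics, of levels $1-\eps\alpha$ and $1-(1-\eps)\alpha$. Theorem~\ref{t41} still holds, by the Markov and Berry--Esseen inequalities.
\end{remark}

\section{Length at central, intermediate and extreme orders}

\begin{theorem}[Length of the exact interval]\label{t41}
Under Conditions E1--E3, for fixed $\eps$,
\begin{equation}\label{upper}
\frac{\len\cC_\eps}{s_T}\le\frac{2c_\eps}{\sqrt{1-\eps}}+o_p(1)+O_p\Bigl(\Bigl(\frac{d^3}k\Bigr)^{1/4}\Bigr).
\end{equation}
In particular, if $d^3=o(k)$ and $\eps\to0$ slowly enough, then $\len\cC_\eps\le\{2z_0+o_p(1)\}s_T$.
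\end{theorem}

Under heteroscedasticity one can improve on the Wald interval. Compute $\widehat H$ in \eqref{F3} from the first $\lceil\eps T\rceil$ observations. Put $\omega(x)=1/\widehat H(x)$ where this is positive and finite, and $\omega(x)=1$ elsewhere. Let $\cC^\omega_\eps$ be the interval of Section~3 computed from the remaining pairs $(\omega(X_t)Y_t,\omega(X_t)X_t)$. These pairs satisfy \eqref{model} with the same $\beta$, so $\cC^\omega_\eps$ is exact. Define
\[
(s_T^*)^2=\frac{\sigma^2(1-\tau)}k\,\psi'\{E[g(0|X)^2XX']\}^{-1}\psi\le s_T^2 .
\]
For fixed $\tau$ this is the efficiency bound of Newey and Powell (1990).

\begin{theorem}[The extremal model]\label{t42}
Consider i.i.d.\ data from Example~\ref{ex}, with $\psi$ fixed and $\beta=\beta(\tau)$.
\begin{enumerate}
\item[(i)] Under R1--R3, as $\tau\to0$ and $k\to\infty$,
\[
\len\cC_\eps^\omega\le\{2c_\eps/(1-\eps)+o_p(1)\}s_T^* .
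\]
\item[(ii)] In the same setting, no exact intervals $\cC$ satisfy $P(\len\cC\le2cs_T^*)\to1$ with $c<z_0$.
\item[(iii)] Assume R1 and R2 and continuous conditional distributions, and let $\lambda=\min_{u'Qu=1}E|u'X|$. If $k\to k_\infty<\infty$ and $k_\infty/d>128/(\eps\alpha\lambda^2)$, then $\len\cC_\eps=O_p(1/a_T)$.
\end{enumerate}
\end{theorem}

\begin{remark}[\textit{One interval for all orders}]
The same interval $\cC_\eps$ has nearly the Wald length at central and intermediate orders, and the extreme value rate in (iii). The user need not decide which approximation applies. The ratio $k/d$ in (iii) is the dimension-adjusted order of Chernozhukov and Fern\'andez-Val (2011).
\end{remark}

\section{The cost of exactness with many regressors}\label{s5}

The last term of \eqref{upper} cannot be removed by another construction. This is so even if coverage is required only asymptotically, and only over the following small family of i.i.d.\ laws.

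Let $d\ge2$ and $X=(1,W')'$ with $W\sim N(0,I_{d-1})$. Call a continuous density $f$ \textit{admissible} if $\phi/3\le f\le2\phi$. Under $P_{\gamma,f}$, a coin independent of $W$ selects
\begin{equation}\label{family}
Y=\begin{cases}W'\gamma+e,&\text{with probability }2\tau,\\ 3+|W|,&\text{with probability }1-2\tau,\end{cases}
\end{equation}
where $e$ has density $f$ and is independent of the rest. The second branch only places the bulk of the data above the tail. For $\tau=1/2$, \eqref{family} is the ordinary location shift model.

Let $\cG_T$ consist of these laws with $|\gamma|\le1$ and $f$ admissible. Since $|\med f|<1$, each satisfies \eqref{model} with $\beta=(\med f,\gamma')'$. We take $\psi'\beta$ to be the intercept and require only
\begin{equation}\label{weak}
\liminf_{T\to\infty}\ \inf_{P_{\gamma,f}\in\cG_T}P_{\gamma,f}(\med f\in\cC)\ge1-\alpha .
\end{equation}
Length is evaluated at the Gaussian members $P_\gamma=P_{\gamma,\phi}$. They satisfy E1 and E2 uniformly, with $\sigma=1$, $g=2\phi$ and $s_T^2=\pi(1-\tau)/(2k)$.

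\begin{theorem}[Lower bound for all intervals]\label{t51}
Suppose $d\log T=o(k)$. For each $\eta>0$ there is $c>0$ such that all intervals satisfying \eqref{weak}, and hence all exact intervals, obey
\[
\liminf_{T\to\infty}\ \sup_{|\gamma|\le1}P_\gamma\Bigl(\frac{\len\cC}{s_T}\ge c\Bigl\{1+\Bigl(\frac{d^3}{k\log d}\Bigr)^{1/4}\Bigr\}\Bigr)\ge1-2\alpha-\eta .
\]
\end{theorem}

\begin{remark}[\textit{The threshold}]
Under E3(a), exact intervals of length $O_p(s_T)$ at all regular laws exist if $d^3=O(k)$, and do not exist if $d^3/(k\log k)\to\infty$. The obstacle is the coverage guarantee. At $P_\gamma$ itself, least squares on the first branch of \eqref{family} estimates the intercept at rate $k^{-1/2}$ whenever $d=o(k)$.
\end{remark}

\begin{remark}[\textit{Slopes}]\label{slopes}
Add an independent random sign $D$ to the regressors, and replace $(Y,W)$ by $(DY,DW)$ in the first branch of \eqref{family}. The conditional quantile becomes $D\med f+W'\gamma$. This change can be made inside the reduction of Section~\ref{reduce}. Hence Theorems~\ref{t51} and~\ref{t61}(ii) also hold for exact intervals for the effect of a randomized binary treatment.
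\end{remark}

\section{The cost of exactness in polynomial time}

The set $\cA^*$ is a union of faces of an arrangement of at most $T$ hyperplanes. Thus $\cC_\eps$ can be computed from $T^{O(d)}$ linear programs, which is polynomial for fixed $d$ only. A faster interval is obtained from
\[
\cB=\bigl\{b\colon L_1(b)-L_1(\tilde\beta)\le(2kd/\alpha)^{1/2}\,|\hQ_0^{1/2}(b-\tilde\beta)|_\infty\bigr\}.
\]
This is a split-sample loss comparison of the kind studied by Takatsu and Kuchibhotla (2025). The maximum norm makes it a union of $2d$ polyhedra. Let $\cC^{\rm LP}$ be the smallest closed interval containing $\{\psi'b\colon b\in\cB\}$ if \eqref{check} holds, and the whole line otherwise. It requires $4d+1$ linear programs.

The matching lower bound uses the hardness of continuous learning with errors. Algorithms may be randomized and read polynomially many digits of each real number. We suppress rounding from the notation.

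\begin{conditionL}
Let $x_t\sim N(0,I_m)$ be independent. Under the null hypothesis, the $z_t$ are independent of the $x_t$ and i.i.d.\ uniform on $[0,1)$. Under the alternative,
\[
z_t=\sqrt m\,x_t'u+N_t/4\pmod 1,
\]
where $u$ is an unobserved uniform unit vector and the $N_t$ are independent standard normal variables. For every sequence of tests based on pairs $(x_t,z_t)$ and computed by circuits of size polynomial in $m$, the difference of the two rejection probabilities tends to zero as $m\to\infty$.
\end{conditionL}

This is the problem of Bruna, Regev, Song and Tang (2021), with their parameters $(\beta,\gamma)$ equal to $(\sqrt{2\pi}/4,\sqrt{2\pi m})$. They prove that a successful polynomial time test would give a polynomial time quantum algorithm approximating the worst-case lattice problems SIVP and GapSVP within a factor $\tilde O(m)$. No such algorithm is believed to exist.

\begin{theorem}[Polynomial time intervals]\label{t61}
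\leavevmode
\begin{enumerate}
\item[(i)] The interval $\cC^{\rm LP}$ is exact. Under E1--E3, $\len\cC^{\rm LP}=O_p(\sqrt d\,s_T)$.
\item[(ii)] Assume Condition CLWE, $d\log T=o(k)$ and $T\le d^{O(1)}$. If $\cC$ satisfies \eqref{weak} and is computable in time polynomial in $T$ and $d$, then, for every $\theta>0$,
\[
\liminf_{T\to\infty}\ \sup_{|\gamma|\le1}P_\gamma\bigl(\len\cC\ge d^{1/2-\theta}s_T\bigr)\ge1-2\alpha .
\]
\end{enumerate}
\end{theorem}

\begin{remark}[\textit{The role of smoothness}]
The error densities used in (ii) oscillate on a scale finer than $\sqrt{d/k}$. This moves the quantile, and under Condition CLWE no fast algorithm can detect it. Wald, rank and bootstrap intervals rely on assumptions that exclude such densities. By (ii), no polynomial time diagnostic can take the place of those assumptions.
\end{remark}

\section{An illustrative example}

Let $d\asymp k^a$ with $0<a<1$, and let $T$ be polynomial in $k$. The table gives the optimal length of an exact interval over regular laws, in standard errors and up to factors $k^{o(1)}$.
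\begin{center}
\begin{tabular}{lcc}
\hline
&$a<1/3$&$a>1/3$\\ \hline
Unrestricted computation&$1$&$k^{(3a-1)/4}$\\
Polynomial time, under Condition CLWE&$k^{a/2}$&$k^{a/2}$\\ \hline
\end{tabular}
\end{center}
For $a=1/4$, for instance, there is an exact interval essentially as short as the Wald interval. Every exact interval computable in polynomial time is longer, at some Gaussian law, by a factor of at least $k^{1/8-o(1)}$.

\section{Conclusion}

With few regressors, tail assumptions are needed to describe the length of a good confidence interval, but not to secure its coverage. With many regressors, doing without such assumptions has a statistical cost that starts near $d=k^{1/3}$. Under Condition CLWE it also has a computational cost at every polynomial growth rate of $d$. Three questions remain open. Theorems~\ref{t41} and~\ref{t51} differ by a factor $(\log d)^{1/4}$. At extreme orders we obtain a rate but no optimal constant. Finally, coverage is proved for dependent data, but length only for i.i.d.\ data.

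\section{Proofs}

Throughout, $C$ denotes constants that do not depend on $T$.

\subsection{Proof of Theorem~\ref{t31}}

Condition on the pilot sample, and suppose $\hQ_0$ is nonsingular. Put $\zeta_t=\ind(Y_t\le X_t'\beta)-\tau$. Given $\cF_t$, it has mean zero and variance $\tau(1-\tau)$. All indices below run over $I_1$.

\step{Part 1.} Let $\chi_t$ be the indicator that $\sum_{s\le t}X_sX_s'\preceq2n_1\hQ_0$. It is $\cF_t$-measurable and nonincreasing in $t$. Hence $S^\circ=\sum_t\chi_tX_t\zeta_t$ is a sum of bounded martingale differences, and
\begin{equation}\label{cov}
ES^\circ S^{\circ\prime}\preceq2k\hQ_0 .
\end{equation}
Under \eqref{check}, $S^\circ=S_1(\beta)$. By Markov's inequality, the probability that \eqref{check} holds and $\beta\notin\cA$ is at most $\eps\alpha$.

\step{Part 2.} We show that Step 3 removes $\beta$ with probability at most $(1-\eps)\alpha$. The argument is Lindeberg's, in its martingale form [cf.\ Bolthausen (1982)]. We may assume that $\hat v$ exists and is nonzero.

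Replace $w_t$ by zero from the first time at which $|w_t|>\varrho$ or $\tau(1-\tau)\sum_{s\le t}w_s^2>1+\varrho$. The new weights are $\cF_t$-measurable, and equal the old ones when the checks of Step 3 pass. With these weights, put
\[
M_t=\sum_{s\le t}w_s\zeta_s,\qquad \sigma_t^2=\tau(1-\tau)w_t^2,\qquad R_t=1+\varrho-\sum_{s\le t}\sigma_s^2\ge0 .
\]
Let $\varphi$ be even, equal to $0$ on $[0,z_\eps]$ and to $1$ on $[c_\eps,\infty)$, and equal to $10y^3-15y^4+6y^5$ at $z_\eps+\eps y$ for $0\le y\le1$. Then $0\le\varphi\le1$, $|\varphi''|\le6/\eps^2$, and $\varphi''$ has Lipschitz constant $60/\eps^3$. The function $F(x,s)=E\varphi(x+\sqrt sN)$ has Lipschitz constant $3/\eps^2$ in $s$.

Given $\cF_t$, we have $F(x,R_{t-1})=EF(x+\sigma_tN,R_t)$. The variables $w_t\zeta_t$ and $\sigma_tN$ have the same first two conditional moments. Since $\sigma_t\le\varrho/2$, their third absolute moments sum to at most $1.8\varrho\sigma_t^2$. Taylor's formula gives
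\[
E[F(M_t,R_t)\mid\cF_t]\le F(M_{t-1},R_{t-1})+18\varrho\sigma_t^2/\eps^3 .
\]
Summing over $t$,
\[
EF(M_T,R_T)\le F(0,1+\varrho)+20\varrho/\eps^3\le(1-2\eps)\alpha+3\varrho/\eps^2+20\varrho/\eps^3 .
\]
If Step 3 removes $\beta$, then $|M_T|>c_\eps$ and $R_T\le2\varrho$, so $F(M_T,R_T)\ge1-6\varrho/\eps^2$. The probability of removal is therefore at most $(1-2\eps)\alpha+25\varrho/\eps^3=(1-\eps)\alpha$. Adding the bound of Part 1 completes the proof.\hfill$\square$

\subsection{Linearization of the score}\label{plin}

The interval $\cC_\eps$ is equivariant under regression shifts, rescaling of $Y$ and linear changes of $X$, apart from the choice of minimizers. Our bounds hold for every such choice. So assume E1--E3 with
\[
\beta=0,\qquad\sigma=1,\qquad Q=I,\qquad|\psi|=1 .
\]
Then $Y_t=U_t$, $K^{-1}I\preceq J\preceq KI$ and $s_T\asymp k^{-1/2}$. Put $r=\sqrt{d/k}\to0$ and $k_i=\tau n_i\asymp k$.

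We use Bernstein's inequality in the following form. If $Z_1,\dots,Z_n$ are i.i.d.\ with $nE|Z_1|^j\le j!\,C^jv$ for all integers $j\ge2$, then
\begin{equation}\label{bern}
P\Bigl(\Bigl|\sum_t(Z_t-EZ_t)\Bigr|>C'(\sqrt{vx}+x)\Bigr)\le2e^{-x},\qquad x>0.
\end{equation}
The maximum of a seminorm on the unit sphere is at most twice its maximum on a fixed net of $5^d$ points. The same holds for the absolute value of a quadratic form, with $9^d$ points. Since $P(|U|\le1\mid X)\le C\tau$, these facts and E1 give
\begin{equation}\label{gram}
\|\hQ_i-I\|\pto0,\qquad\Bigl\|\sum_t\ind(|U_t|\le1)X_tX_t'\Bigr\|=O_p(k).
\end{equation}
Also $E|S_i(0)|^2\le kd$.

\begin{lemma}[Uniform linearization]\label{lin}
For fixed $M$ and $i=0,1$,
\[
\Delta_i(M)\equiv\sup_{|b|\le Mr}\ \sup_{s\in\partial L_i(b)}|s-S_i(0)-k_iJb|=O_p(d^{3/4}k^{1/4})+o(\sqrt k).
\]
In particular, $\Delta_i(M)=o_p(\sqrt{kd})$.
\end{lemma}

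\begin{proof}
Sums run over $I_i$, and constants may depend on $M$. Let $\cN_j$ be an $Mr2^{-j}$-net in the ball $|b|\le Mr$, with at most $(3\cdot2^j)^d$ points and $\cN_0=\{0\}$. Let $j_*=O(\log(k/d))$ be the first $j$ with $Mr2^{-j}\le r^4$. For $b$ in the ball, take $b_0\in\cN_{j_*}$ with $|b-b_0|\le r^4$.

Every $s\in\partial L_i(b)$ equals $\sum_tX_t(\iota_t-\tau)$, where $\ind(U_t<X_t'b)\le\iota_t\le\ind(U_t\le X_t'b)$. Put
\[
D_t(b)=\ind(|U_t|\le1)\{\ind(U_t\le X_t'b)-\ind(U_t\le0)\}.
\]
Then
\begin{equation}\label{dec}
\begin{aligned}
s-S_i(0)=\sum_tX_tD_t(b_0)&+\sum_{|U_t|\le1}X_t\{\iota_t-\ind(U_t\le X_t'b_0)\}\\
&+\sum_{|U_t|>1}X_t\{\iota_t-\ind(U_t\le0)\}.
\end{aligned}
\end{equation}

\step{Step 1: the mean of the first sum.} Treating $|X'b|\le1$ and $|X'b|>1$ separately, E2 gives
\[
|E[D_t(b)\mid X_t]-\tau g(0|X_t)X_t'b|\le\tau\{2K|X_t'b|^{3/2}+\eta_T|X_t'b|/\sqrt d\}.
\]
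Multiply by $|u'X_t|$ for a unit vector $u$, and use E1. The mean of the first sum differs from $k_iJb_0$ by at most
\[
Ck(r^{3/2}+\eta_Tr/\sqrt d)=C(d^{3/4}k^{1/4}+\eta_T\sqrt k).
\]
Moreover, $|k_iJ(b-b_0)|\le Cd$.

\step{Step 2: its fluctuation.} For unit $u$ and $j\ge2$,
\[
E|u'X_t\{D_t(b_1)-D_t(b_2)\}|^j\le C\tau E|u'X|^j|X'(b_1-b_2)|\le j!\,C^j\tau|b_1-b_2| .
\]
Link each point of $\cN_j$ to a nearest point of $\cN_{j-1}$. Apply \eqref{bern} to every link and every $u$ in a net of the sphere, with $x=j(Cd+y)$. The total failure probability is at most $2\sum_{j\ge1}e^{-jy}$, which is small for large $y$. Uniformly in $b_0$, the centered first sum is therefore
\[
O_p\Bigl(\sum_{j\le j_*}\bigl\{\sqrt{kr2^{-j}jd}+jd\bigr\}\Bigr)=O_p\bigl(d^{3/4}k^{1/4}+d\log^2(k/d)\bigr).
\]

\step{Step 3: the second sum.} We have
\[
|\iota_t-\ind(U_t\le X_t'b_0)|\le\ind(|U_t-X_t'b_0|\le r^2)+r^{-2}|X_t'(b-b_0)| .
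\]
By Cauchy--Schwarz and \eqref{gram}, the last term contributes $O_p(kr^2)=O_p(d)$. The first contributes at most the maximum over unit $u$ of the seminorm
\[
\sum_t|u'X_t|\,\ind(|U_t|\le1,\ |U_t-X_t'b_0|\le r^2).
\]
For fixed $(u,b_0)$, this sum has mean at most $Ckr^2=Cd$ and satisfies \eqref{bern} with $v=Cd$. A union bound over the two nets gives $O_p(d\log(k/d))$.

\step{Step 4: the third sum.} Its nonzero terms belong to $I(b)=\{t\colon|X_t'b|>1\}$. Under E3(b) this set is eventually empty for all $b$ in the ball. Consider E3(a). By E1, for a set $I$ of $m$ indices and unit $u$,
\[
P\Bigl(\sum_{t\in I}(u'X_t)^2>K^2y\Bigr)\le2^me^{-y}.
\]
Take $y=d\log9+3m\log T$ and a union bound over $m$, $I$ and a net. With probability tending to one, $\|\sum_{t\in I}X_tX_t'\|\le C(d+\#I\log T)$ for all $I$. On this event,
\[
\#I(b)\le\sum_{t\in I(b)}(X_t'b)^2\le Cr^2(d+\#I(b)\log T).
\]
Since $r^2\log T\to0$, eventually $\#I(b)\le Cr^2d$, and hence $\#I(b)\log T\le d$. The third sum then has norm at most $\max_{|u|=1}\sum_{t\in I(b)}|u'X_t||X_t'b|\le Crd$.

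Since $d\log^2(k/d)=O(d^{3/4}k^{1/4})$, the four steps prove the lemma.
\end{proof}

Subgradients of a convex function are monotone. Hence, if $|b|>Mr$, $u=b/|b|$ and $s\in\partial L_i(b)$,
\[
u's\ge u'S_i(Mru)\ge k_iMr/K-|S_i(0)|-\Delta_i(M).
\]
Recall that $kr=\sqrt{kd}$. For all $B,\eta>0$, there is thus an $M$ such that, for large $T$ and with probability at least $1-\eta$,
\begin{equation}\label{growth}
b's/|b|\ge B\sqrt{kd}\qquad\text{for all }|b|>Mr,\ s\in\partial L_i(b),\ i=0,1 .
\end{equation}

\subsection{Proof of Theorem~\ref{t41}}

Keep the normalization of Section~\ref{plin}. By \eqref{gram}, \eqref{check} holds with probability tending to one, and $\ell/\sqrt{kd}\pto1$. By \eqref{growth}, $\check\beta$ exists, and $\tilde\beta$, $\check\beta$ and all of $\cA$ lie in the ball $|b|\le Mr$, with probability arbitrarily close to one for large $M$. Work on this event, and put $\Delta=\max_i\Delta_i(M)$.

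The optimality conditions are $0\in\partial L_0(\tilde\beta)$ and $\ell\psi\in\partial L_0(\check\beta)$. By Lemma~\ref{lin}, $v=k_0\hat v/\ell$ satisfies
\begin{equation}\label{dir}
|Jv-\psi|\le2\Delta/\ell=o_p(1).
\end{equation}
Next, $V=v'\hQ_1v/v'\hQ_0v\pto1$. Since $v$ depends only on the pilot sample, $\max_t|w_t|$ is $O_p(\sqrt{\log T/k})$ under E3(a) and $O_p(k^{-1/2})$ under E3(b). So all checks of Step 3 pass with probability tending to one.

For $b_1,b_2\in\cA^*$, \eqref{trim} gives
\[
|v'\{S_1(b_1)-S_1(b_2)\}|\le2c_\eps\{(1-\tau)k_1v'\hQ_0v\}^{1/2}.
\]
Lemma~\ref{lin} and \eqref{dir} now yield
\[
|\psi'(b_1-b_2)|\le2c_\eps\Bigl\{\frac{(1-\tau)v'\hQ_0v}{k_1}\Bigr\}^{1/2}+\frac{2|v|\Delta}{k_1}+\frac{4Mr\Delta}{\ell}.
\]
The first term is $\{2c_\eps/\sqrt{1-\eps}+o_p(1)\}s_T$. The other two are $O_p(\Delta/k)$, which is $s_T\{O_p((d^3/k)^{1/4})+o_p(1)\}$. This proves \eqref{upper}. The last assertion follows by a diagonal argument.\hfill$\square$

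\subsection{Proof of Theorem~\ref{t42}}\label{p42}

\step{Claim (i).} Conditions E1 and E3(b) are immediate. Put $\sigma=c_0\tau q(\tau)$. By \eqref{F2}, the function $l\mapsto x'\{\beta(l\tau)-\beta(\tau)\}/\sigma$ has derivative $H(x)l^{-\xi-1}/c_0+o(1)$, uniformly in $x$ and $l\in[1/2,2]$. For small $c_0$ its range contains $[-2,2]$. Its inverse is $G(u|x)=P(U\le u|x)/\tau$. So $G$ is uniformly Lipschitz on $[-1,1]$, with derivative
\[
g(u|x)=c_0G(u|x)^{\xi+1}/H(x)+o(1)
\]
uniformly. This gives E2, with $g(0|x)\to c_0/H(x)$.

Take any deterministic weights $\omega_T\to1/H$ uniformly. The intercept ensures that $\omega_T(X)X$ determines $X$. The weighted pairs thus satisfy E1--E3, with $\sigma$ multiplied by a small constant. For them, and a sample of size $T'\sim(1-\eps)T$, \eqref{se} becomes
\[
\frac{\sigma^2(1-\tau)}{\tau T'}\psi'J_\omega^{-1}E[\omega_T(X)^2XX']J_\omega^{-1}\psi\sim\frac{(s_T^*)^2}{1-\eps},
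\]
where $J_\omega=E[\omega_T(X)g(0|X)XX']$. Theorem~\ref{t41} gives the claim for such weights. By \eqref{F3}, conditioning on the first block and passing to almost surely convergent subsequences extends it to $\omega$.

\step{Claim (ii).} Put $I_*=E[g(0|X)^2XX']/(1-\tau)$ and, for $\theta\in\R$, $b=\theta I_*^{-1}\psi/(k\psi'I_*^{-1}\psi)^{1/2}$. Write $G=G(X'b|X)$. Let $P^\theta$ have density $1+Z$ with respect to $P$, where
\[
Z=-\frac{(G-1)\{\ind(U\le X'b)-\tau G\}}{G(1-\tau G)} .
\]
Then $E[Z|X]=0$, and $1+Z=1/G$ on $\{U\le X'b\}$. So $P^\theta$ satisfies \eqref{model} with coefficient $\beta+\sigma b$, and $\sigma\psi'b=\theta s_T^*$.

By E2, $Z=O(k^{-1/2})$ uniformly, and $TE(Z-Z^\circ)^2\to0$ for
\[
Z^\circ=-g(0|X)X'b\,\{\ind(U\le0)-\tau\}/(1-\tau).
\]
The variable $Z^\circ$ is linear in $\theta$, and $TE(Z^\circ)^2=\theta^2$. The log likelihood ratio is therefore $\theta N_T-\theta^2/2+o_p(1)$, with $N_T$ asymptotically standard normal.

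Suppose that $\cC$ is exact and $P(\len\cC\le2cs_T^*)\to1$. By contiguity the same limit holds under each $P^\theta$. Write the midpoint of $\cC$ as $\psi'\beta+\hat\theta s_T^*$. Then $\limsup P^\theta(|\hat\theta-\theta|>c)\le\alpha$ for every $\theta$. The local asymptotic minimax theorem [van der Vaart and Wellner (1996), Theorem 3.11.5] states that
\[
\sup_{\Theta\text{ finite}}\liminf_T\max_{\theta\in\Theta}P^\theta(|\hat\theta-\theta|>c)\ge P(|N|>c).
\]
Hence $c\ge z_0$.

\step{Claim (iii).} Take $Q=I$, and put $\bar U_t=a_T(Y_t-X_t'\beta)$ and $\bar k=(1-\eps)k_\infty$. It suffices to show that, with probability arbitrarily close to one for large $\rho$ and then large $T$,
\begin{equation}\label{ext}
u'S_1(\beta+\rho u/a_T)\ge\bar k\lambda/4\qquad\text{for all unit }u .
\end{equation}
Indeed, the left side is nondecreasing in $\rho$, $\hQ_0\pto I$, and $(\bar k\lambda/4)^2>2k_\infty d/(\eps\alpha)$. So \eqref{ext} confines $\cA$ to the ball $|b-\beta|\le\rho/a_T$.

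Let $\bar x$ bound $|X|$, and let indices run over $I_1$. For any $\theta>0$, the left side of \eqref{ext} is at least
\[
\sum_t(u'X_t-\theta)^+\ind(\bar U_t\le\rho\theta)-\theta\,\#\{\bar U_t\le0\}-\bar x\,\#\{\bar U_t\le-\rho\theta\}-\tau\sum_tu'X_t .
\]
The last term converges in probability to $-\bar ku'EX$, uniformly in $u$. The first count has mean at most $k$. Fix $\theta<\lambda/8$ so small that $\theta$ times this count is at most $\bar k\lambda/8$ with high probability.

The event $E_t(l)=\{Y_t\le X_t'\beta(l/T)\}$ has probability $l/T$ and is independent of $X_t$. Given a small $l_1$ and a large $l_2$, \eqref{F1} provides $\rho$ such that
\[
\{\bar U_t\le-\rho\theta\}\subset E_t(l_1),\qquad E_t(l_2)\subset\{\bar U_t\le\rho\theta\}.
\]
The second count then vanishes with probability at least $1-l_1$.

If $E(u'X)^+\le\lambda/4$, then $-u'EX=E|u'X|-2E(u'X)^+\ge\lambda/2$, and \eqref{ext} follows. Otherwise $E(u'X-\theta)^+\ge\lambda/8$. The regressors for which $E_t(l_2)$ occurs form an i.i.d.\ sample of binomial size, with mean about $(1-\eps)l_2$. By the uniform law of large numbers, for large $l_2$ the first term exceeds $l_2\lambda/32$ for all such $u$ with high probability. This outweighs the other terms and gives \eqref{ext}.\hfill$\square$

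\subsection{Reduction to a testing problem}\label{reduce}

Both lower bounds use one representation of the Gaussian regression model. It splits the noise as in work on lattice problems [cf.\ Peikert (2010) and Brakerski and D\"ottling (2020)].

Put $p=d-1$, $n=\lceil3k\rceil$ and $\nu=\kappa/n$, where $0<\kappa\le1/36$ is fixed. For an $n'\times p'$ standard Gaussian matrix with $n'\ge p'$, each of the events
\begin{equation}\label{DS}
s_{\max}>\sqrt{n'}+\sqrt{p'}+t,\qquad s_{\min}<\sqrt{n'}-\sqrt{p'}-t
\end{equation}
for its singular values has probability at most $e^{-t^2/2}$ [Davidson and Szarek (2001)]. Let $A$ be an $n\times p$ standard Gaussian matrix with rows $W_t'$, conditioned on $\Omega=\{\|A\|^2\le9n\}$. By \eqref{DS}, this conditioning changes its law by $o(1)$ in total variation. Given $A$, draw independently
\[
\gamma_1,\gamma_2\sim N(0,\nu I_p),\qquad Z^{(1)}\sim N(0,\tfrac12I_n-2\nu AA'),\qquad Z^{(2)}\sim N(0,\tfrac12I_n),
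\]
and put
\begin{equation}\label{rep}
R=A\gamma_1+Z^{(1)}+Z^{(2)},\qquad y=A\gamma_1+R,\qquad\gamma=\gamma_1+\gamma_2 .
\end{equation}
Let $e=y-A\gamma=R-A\gamma_2$, and call the joint law $\bP$. It has two properties.
\begin{enumerate}
\item[(a)] The vector $e=A(\gamma_1-\gamma_2)+Z^{(1)}+Z^{(2)}$ is $N(0,I_n)$ and independent of $(A,\gamma)$, because $\gamma_1-\gamma_2$ and $\gamma_1+\gamma_2$ are independent.
\item[(b)] The vector $\gamma_2$ is independent of $(A,\gamma_1,y)$, and $R\sim N(0,I_n-\nu AA')$ given $A$.
\end{enumerate}
For admissible $f$, define $\bQ$ by
\begin{equation}\label{Q}
\frac{d\bQ}{d\bP}=\prod_{t\le n}\frac{f(e_t)}{\phi(e_t)} .
\end{equation}
By (a), under $\bQ$ the pair $(A,\gamma)$ keeps its law, and the $e_t$ are independent of it and i.i.d.\ with density $f$.

Turn $(A,y)$ into a sample of size $T$ as follows. Toss $T$ coins with success probability $2\tau$. At the successes use the pairs $(W_t,y_t)$ in order. At the failures generate the second branch of \eqref{family}. By Chebyshev's inequality, $n$ pairs suffice with probability at least $1-2/k$. Let $E_\delta$ be the event that the interval computed from this sample has $\sup\cC\ge\delta$.

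\begin{lemma}[Length and testing]\label{test}
If $d=o(k)$, \eqref{weak} holds and $\med f\ge\delta>0$, then
\[
\sup_{|\gamma|\le1}P_\gamma(\len\cC\ge\delta)\ge1-2\alpha-|\bQ(E_\delta)-\bP(E_\delta)|-o(1).
\]
\end{lemma}

\begin{proof}
We have $E|\gamma|^2=2\kappa p/n\to0$. Up to $o(1)$ in total variation, the sample is thus drawn from a mixture over $|\gamma|\le1$ of the laws $P_\gamma$ under $\bP$, and of the laws $P_{\gamma,f}$ under $\bQ$. By \eqref{weak}, $\bQ(E_\delta)\ge1-\alpha-o(1)$ and $\bP(0\in\cC)\ge1-\alpha-o(1)$. On $E_\delta\cap\{0\in\cC\}$ the length is at least $\delta$.
\end{proof}

To bound medians, let $f_{\rm odd}(u)=\{f(u)-f(-u)\}/2$. Then $\int_{-\infty}^0f=1/2-\int_0^\infty f_{\rm odd}$ and $f\le2\phi(0)$. This gives the first relation below when its right side is positive:
\begin{equation}\label{med}
\med f\ge\frac1{2\phi(0)}\int_0^\infty f_{\rm odd},\qquad
\int_0^\infty\phi(u)\sin(su)\,du=\frac{\phi(0)}s+O(s^{-2}).
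\end{equation}
The second follows from two integrations by parts.

\subsection{Proof of Theorem~\ref{t51}}

By passing to subsequences, it suffices to treat two cases.

If $d^3\le k\log d$, take $f(u)=\phi(u)\{1+(\kappa/n)^{1/2}\sin u\}$. The ratio \eqref{Q} has second moment at most $e^\kappa$. By \eqref{med}, $\med f$ is at least a positive multiple of $(\kappa/n)^{1/2}$. Lemma~\ref{test} with small $\kappa$ gives the claim.

From now on let $d^3>k\log d$, so that $p\to\infty$. We perturb $\phi$ near its median and at high frequencies only. As in deconvolution [cf.\ Fan (1991)], the perturbation is hidden by a Gaussian shift, here $W_t'\gamma_2$.

\step{Step 1: the alternative.} Define $h>0$, $\mu>0$, $\Lambda$ and $f$ by
\[
h^2=\frac{\nu p}{8\log p},\qquad4n\mu^2h=\frac p{64},\qquad
\Lambda(u)=\mu\int_1^2\sin(su/h)\,ds,\qquad f=\phi\,(1+\Lambda).
\]
Then $h\to0$ and $\mu^4=O(p\log p/n)\to0$. Since $\Lambda$ is odd and $|\Lambda|\le\mu$, $f$ is eventually an admissible density. By \eqref{med}, $\med f\ge\mu h\{\log2+o(1)\}/2$. Hence, for large $T$,
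\begin{equation}\label{shift}
\med f\ge\mu h/3=c(\kappa)\,(p/n)^{3/4}(\log p)^{-1/4},\qquad c(\kappa)>0.
\end{equation}

\step{Step 2: decoupling.} By (b), the likelihood ratio $\mathcal L$ of $(A,\gamma_1,y)$ is the average of \eqref{Q} over $\gamma_2$. With $\gamma_3$ an independent copy of $\gamma_2$,
\begin{equation}\label{second}
E_{\bP}\mathcal L^2=E\prod_{t\le n}\{1+\Lambda(R_t-W_t'\gamma_2)\}\{1+\Lambda(R_t-W_t'\gamma_3)\}.
\end{equation}
Fix $\gamma_2$ and $\gamma_3$, and let $\Pi$ be the orthogonal projection on their span. Put $A_1=A\Pi$ and $A_0=A-A_1$. These matrices are independent before conditioning on $\Omega$. Put
\[
\Sigma=I_n-\nu AA',\qquad\Sigma_0=I_n-\nu A_0A_0'=\Sigma+\nu A_1A_1' .
\]
On $\Omega$ we have $\Sigma\succeq(1-9\kappa)I_n$, while $\nu A_1A_1'$ has rank at most two and norm at most $9\kappa$. Therefore $\det\Sigma_0/\det\Sigma\le(1-9\kappa)^{-2}$ and $\Sigma^{-1}\succeq\Sigma_0^{-1}$. So the $N(0,\Sigma)$ density is everywhere at most $(1-9\kappa)^{-1}$ times the $N(0,\Sigma_0)$ density.

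The integrand in \eqref{second} is nonnegative, and $\Omega\subset\{\|A_0\|^2\le9n\}$. At the cost of a factor $(1+o(1))/(1-9\kappa)$, we may thus compute \eqref{second} under the following law. The matrix $A_0$ is conditioned on $\|A_0\|^2\le9n$, $R\sim N(0,\Sigma_0)$ given $A_0$, and $A_1$ is unconditioned and independent of $(A_0,R)$.

Since $\Sigma_0\succeq I_n/2$, write $R=\bar R+Z$ with $Z\sim N(0,I_n/2)$ independent of the rest. The variables $W_t'\gamma_2$ and $W_t'\gamma_3$ depend only on row $t$ of $A_1$. Given $\bar R$, the $n$ factors in \eqref{second} are now independent.

\step{Step 3: one factor.} Let $\lambda_*$ be the smaller eigenvalue of the Gram matrix of $(\gamma_2,\gamma_3)$. Expectations in this step are conditional on $(\bar R,\gamma_2,\gamma_3)$. The characteristic function of $Z_t$ gives
\[
|E\Lambda(R_t-W_t'\gamma_j)|\le\mu e^{-1/(4h^2)},\qquad j=2,3 .
\]
For the cross term, write the product of two sines as half the difference of two cosines. For $s_2,s_3\in[1,2]$, their expectations are at most, in absolute value,
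\[
\exp\Bigl\{-\frac{(s_2\mp s_3)^2}{4h^2}-\frac{|s_2\gamma_2\mp s_3\gamma_3|^2}{2h^2}\Bigr\}
\le\exp\Bigl\{-\frac{(s_2-s_3)^2}{4h^2}-\frac{\lambda_*}{h^2}\Bigr\}.
\]
Integrating over $s_2$ and $s_3$,
\[
|E\Lambda(R_t-W_t'\gamma_2)\Lambda(R_t-W_t'\gamma_3)|\le4\mu^2he^{-\lambda_*/h^2}.
\]
The conditional expectation of the product is therefore at most
\[
\exp\bigl\{2n\mu e^{-1/(4h^2)}+(p/64)e^{-\lambda_*/h^2}\bigr\}.
\]

\step{Step 4: conclusion.} Since $3\le p\le n$ eventually, $1/(4h^2)=2n\log p/(\kappa p)\ge72\log n$. The first term in the exponent thus tends to zero. By \eqref{DS} with $t=\sqrt p/4$, for $p\ge32$ we have $\lambda_*\ge\nu p/4$ except with probability $e^{-p/32}$. In that case $e^{-\lambda_*/h^2}\le p^{-2}$. Hence
\[
E_{\bP}\mathcal L^2\le\frac{1+o(1)}{1-9\kappa}\bigl\{e^{1/(64p)}+e^{-p/32+p/64}\bigr\}\le1+12\kappa+o(1).
\]
The total variation distance between the two laws of $(A,y)$ is then at most $\sqrt{3\kappa}+o(1)$. Choose $\kappa$ with $\sqrt{3\kappa}\le\eta$, and apply Lemma~\ref{test} with \eqref{shift}.\hfill$\square$

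\subsection{Proof of Theorem~\ref{t61}}

\step{Claim (i).} By convexity, $L_1(\beta)-L_1(\tilde\beta)\le(\beta-\tilde\beta)'S_1(\beta)$. By \eqref{cov} and Chebyshev's inequality, with probability at least $1-\alpha$,
\[
(\beta-\tilde\beta)'S^\circ\le(2k/\alpha)^{1/2}|\hQ_0^{1/2}(\beta-\tilde\beta)|\le(2kd/\alpha)^{1/2}|\hQ_0^{1/2}(\beta-\tilde\beta)|_\infty .
\]
Since $S^\circ=S_1(\beta)$ under \eqref{check}, the interval is exact.

For the length, enlarge $\cB$ by replacing the maximum norm with the Euclidean norm. The enlarged set is equivariant, so we may normalize as in Section~\ref{plin}. Lemma~\ref{lin} and $\tilde\beta=O_p(r)$ give $L_1(\tilde\beta)-L_1(0)\le\tilde\beta'S_1(\tilde\beta)=O_p(d)$. When $\hQ_0\preceq2I$, every $b\in\cB$ therefore satisfies
\[
L_1(b)-L_1(0)\le2\alpha^{-1/2}\sqrt{kd}\,|b|+O_p(d).
\]
For $|b|>Mr$, integrating \eqref{growth} along a ray gives
\[
L_1(b)-L_1(0)\ge B\sqrt{kd}\,(|b|-Mr)-Mr|S_1(0)|=B\sqrt{kd}\,|b|-O_p(d).
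\]
With $B=1+2\alpha^{-1/2}$, we obtain $\sup_{b\in\cB}|b|=O_p(r)=O_p(\sqrt d\,s_T)$.

\step{Claim (ii).} We may assume $\theta<1/2$. Take $\kappa=1/36$ in Section~\ref{reduce}, and put
\[
m=\lceil p^\theta\rceil,\qquad h^2=\nu p/(2m).
\]
Then $T$, $n$ and $1/h$ are polynomial in $m$, and $h^{-2}\ge m$. We map $n$ pairs $(x_t,z_t)$ from Condition CLWE to $(A,y)$, so that the null gives $\bP$ and the alternative gives $\bQ$, up to $o(1)$ in total variation.

\step{Step 1: the error density.} The density of $N/4$ modulo one is
\[
\vartheta(x)=1+2\sum_{j\ge1}q_j\cos(2\pi jx),\qquad q_j=e^{-\pi^2j^2/8},
\]
and $0.4<\vartheta<1.7$. Let $f(u)=c_h\phi(u)\vartheta(u/h-1/4)$. Its normalizing constant is $c_h=1+O(e^{-2\pi^2/h^2})$, so $f$ is eventually admissible. Its odd part is
\[
2c_h\phi(u)\sum_{j\ge1}q_j\sin(\pi j/2)\sin(2\pi ju/h).
\]
By \eqref{med}, for large $T$,
\[
\med f\ge\frac h{2\pi}\{q_1-q_3/3+q_5/5-\cdots+o(1)\}\ge\frac h{25}\equiv\delta .
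\]
Since $\delta\asymp d^{(1-\theta)/2}k^{-1/2}$, eventually $\delta\ge d^{1/2-\theta}s_T$.

\step{Step 2: a Gaussian hidden vector.} Draw $\rho^2\sim(2m/p)\chi^2_p$. With probability tending to one, $\rho^2\ge m$; otherwise stop. Append $p-m$ independent standard normal coordinates to each $x_t$. Add $(\rho^2-m)^{1/2}$ times the first new coordinate to $z_t$, modulo one. Apply one uniformly random orthogonal matrix to all the extended vectors, and call the results $W_t$.

The $W_t$ are i.i.d.\ $N(0,I_p)$. Under the null, the $z_t$ remain i.i.d.\ uniform and independent of them. Under the alternative, the hidden vector now has norm $\rho$ and an independent uniform direction, and it is independent of the $W_t$. Since $h^2\rho^2\sim\nu\chi_p^2$, up to $o(1)$ in total variation,
\[
z_t=W_t'\gamma_2/h+N_t/4\pmod1,\qquad\gamma_2\sim N(0,\nu I_p).
\]

\step{Step 3: the responses.} Stop if $\Omega$ fails. Otherwise draw $\gamma_1$ and $Z^{(1)}$ as in Section~\ref{reduce}, and put $\bar R=A\gamma_1+Z^{(1)}$. Let $\phi_{1/2}$ be the $N(0,1/2)$ density. Independently over $t$, draw $R_t$ from the set $h(z_t+1/4+\mathbb Z)$, with probabilities proportional to $\phi_{1/2}(R_t-\bar R_t)$. Output $A$ and $y=A\gamma_1+R$. None of these operations uses $\gamma_2$.

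By Poisson summation, uniformly in $x$,
\[
h\sum_{j\in\mathbb Z}\phi_{1/2}(x+hj)=1+O(e^{-\pi^2/h^2}).
\]
So if $z_t$ has conditional density $\pi_t$, extended periodically, then $R_t$ has conditional density
\[
\phi_{1/2}(R_t-\bar R_t)\,\pi_t(R_t/h-1/4)\,\{1+O(e^{-\pi^2/h^2})\}.
\]
The first factor is the conditional density of $R_t$ in \eqref{rep}. The second factor is $1$ under the null. Under the alternative it is
\[
\vartheta\bigl((R_t-W_t'\gamma_2)/h-1/4\bigr)=c_h^{-1}f(e_t)/\phi(e_t).
\]
Multiply over $t$ and use $ne^{-\pi^2/h^2}\to0$. By \eqref{Q}, the law of the output is within $o(1)$ of its law under $\bP$ in the first case, and under $\bQ$ in the second.

\step{Step 4: conclusion.} Steps 2 and 3, the passage to a sample of size $T$, and the computation of $\cC$ take time polynomial in $m$. The draw of $R_t$ can be restricted to the polynomially many points within distance $m$ of $\bar R_t$, with total error $o(1)$. Rejecting on $E_\delta$ is therefore a test of polynomial size. Condition CLWE gives $|\bQ(E_\delta)-\bP(E_\delta)|\to0$, and Lemma~\ref{test} completes the proof.\hfill$\square$

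\section*{References}
\begingroup\small
\begin{list}{}{\leftmargin1.5em\itemindent-1.5em\itemsep0pt\parsep1pt}
\item Andrews, I. (2018). Valid two-step identification-robust confidence sets for GMM. \textit{Rev. Econ. Statist.} \textbf{100} 337--348.
\item Belloni, A., Chernozhukov, V., Chetverikov, D. and Fern\'andez-Val, I. (2019). Conditional quantile processes based on series or many regressors. \textit{J. Econometrics} \textbf{213} 4--29.
\item Berger, R. L. and Boos, D. D. (1994). P values maximized over a confidence set for the nuisance parameter. \textit{J. Amer. Statist. Assoc.} \textbf{89} 1012--1016.
\item Bolthausen, E. (1982). Exact convergence rates in some martingale central limit theorems. \textit{Ann. Probab.} \textbf{10} 672--688.
\item Brakerski, Z. and D\"ottling, N. (2020). Hardness of LWE on general entropic distributions. In \textit{EUROCRYPT 2020}.
\item Bruna, J., Regev, O., Song, M. J. and Tang, Y. (2021). Continuous LWE. In \textit{STOC 2021}. arXiv:2005.09595.
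\item Cella, L. (2023). Finite sample valid probabilistic inference on quantile regression. \textit{Proc. Mach. Learn. Res.} \textbf{215} 109--118.
\item Chaudhuri, S. and Zivot, E. (2011). A new method of projection-based inference in GMM with weakly identified nuisance parameters. \textit{J. Econometrics} \textbf{164} 239--251.
\item Chernozhukov, V. (2005). Extremal quantile regression. \textit{Ann. Statist.} \textbf{33} 806--839.
\item Chernozhukov, V. and Fern\'andez-Val, I. (2011). Inference for extremal conditional quantile models, with an application to market and birthweight risks. \textit{Rev. Econ. Stud.} \textbf{78} 559--589.
\item Chernozhukov, V., Hansen, C. and Jansson, M. (2009). Finite sample inference for quantile regression models. \textit{J. Econometrics} \textbf{152} 93--103.
\item Coudin, E. and Dufour, J.-M. (2009). Finite-sample distribution-free inference in linear median regressions under heteroscedasticity and non-linear dependence of unknown form. \textit{Econom. J.} \textbf{12} S19--S49.
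\item Daouia, A., Stupfler, G. and Usseglio-Carleve, A. (2023). Inference for extremal regression with dependent heavy-tailed data. \textit{Ann. Statist.} \textbf{51} 2040--2066.
\item Davidson, K. R. and Szarek, S. J. (2001). Local operator theory, random matrices and Banach spaces. In \textit{Handbook of the Geometry of Banach Spaces} \textbf{1} 317--366. North-Holland.
\item Diakonikolas, I., Gao, C., Kane, D. M. and Luo, Y. (2026). Adaptive robust confidence sets in high dimensions. arXiv:2610.15723.
\item Diakonikolas, I., Kane, D. M. and Ren, L. (2023). Near-optimal cryptographic hardness of agnostically learning halfspaces and ReLU regression under Gaussian marginals. In \textit{ICML 2023}.
\item Fan, J. (1991). On the optimal rates of convergence for nonparametric deconvolution problems. \textit{Ann. Statist.} \textbf{19} 1257--1272.
\item He, X. and Shao, Q.-M. (2000). On parameters of increasing dimensions. \textit{J. Multivariate Anal.} \textbf{73} 120--135.
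\item Jang, J. and Cand\`es, E. (2023). Tight distribution-free confidence intervals for local quantile regression. arXiv:2307.08594.
\item Koenker, R. and Bassett, G. (1978). Regression quantiles. \textit{Econometrica} \textbf{46} 33--50.
\item Newey, W. K. and Powell, J. L. (1990). Efficient estimation of linear and type I censored regression models under conditional quantile restrictions. \textit{Econometric Theory} \textbf{6} 295--317.
\item Pan, X. and Zhou, W.-X. (2021). Multiplier bootstrap for quantile regression: non-asymptotic theory under random design. \textit{Inf. Inference} \textbf{10} 813--861.
\item Parzen, M. I., Wei, L. J. and Ying, Z. (1994). A resampling method based on pivotal estimating functions. \textit{Biometrika} \textbf{81} 341--350.
\item Peikert, C. (2010). An efficient and parallel Gaussian sampler for lattices. In \textit{CRYPTO 2010}.
\item Romano, J. P. and Wolf, M. (2000). Finite sample nonparametric inference and large sample efficiency. \textit{Ann. Statist.} \textbf{28} 756--778.
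\item Takatsu, K. and Kuchibhotla, A. K. (2025). Honest inference for stochastic optimization. arXiv:2501.07772.
\item van der Vaart, A. W. and Wellner, J. A. (1996). \textit{Weak Convergence and Empirical Processes}. Springer.
\item Welsh, A. H. (1989). On M-processes and M-estimation. \textit{Ann. Statist.} \textbf{17} 337--361.
\end{list}
\endgroup
\end{document}
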